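\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bv}{\mathbf v}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\sH}{\mathsf H}
\newcommand{\sL}{\mathsf L}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sw}{\mathsf w}
\newcommand{\ff}{\mathbf f}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Universality of helical Euler flows]{Universality of the 3D incompressible Euler equations with the flat metric: helical flows with swirl}
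\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the unforced 3D Euler equations on $\R^2\times\T$ are universal for all time, within the class of classical helical solutions with swirl. There is a compact invariant set in $H^k$ on which $n$ fixed wave amplitudes follow any prescribed Lipschitz path in $[0,1]^n$, for all $t\in\R$, up to an arbitrarily small error and time change. In particular the orbits of every finite-dimensional flow on a compact manifold are shadowed. First, we write the helical system as an action principle for the level surfaces of the swirl. Then we construct unstable columnar vortices near which this action is convex up to finitely many waves, and we reduce the problem on the whole time axis to a chain of coupled oscillators by a Nash--Moser scheme. Finally, we drive this chain along the given path and remove the remaining error with the conservation laws.
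\end{abstract}

\maketitle
{\small\noindent{\bf Keywords:} Euler equations; Helical flows; Swirl; Universality; Global solutions; Action principle.}

\section{Introduction and Main results}

We study the Euler equations
\begin{equation}\label{euler}
\partial_t\bv+(\bv\cdot\nabla)\bv=-\nabla P,\qquad \nabla\cdot\bv=0\qquad\text{in }\Omega=\R^2\times\T,\quad \T=\R/2\pi\Z,
\end{equation}
with the Euclidean metric. There is no force and no boundary. For $k\ge3$ these equations define a local flow on the divergence-free fields in $H^k(\Omega)$, see \cite{Ka}. We are concerned with the orbits that exist for all time and stay in a compact set.

\subsection{Backgrounds}
Let $(r,\theta,z)$ be cylindrical coordinates. A flow is \emph{helical} if it is invariant under the Killing field
\[
\xi=m^{-1}\partial_\theta-\partial_z
\]
for some $m>0$. Its \emph{swirl} is $v=\bv\cdot\xi$. Helical flows without swirl are globally regular \cite{Du,ET}, and they include vortices concentrated near a moving helix \cite{DDMW}. Qin and Wan \cite{QW} derived the two-dimensional system for flows with swirl and constructed concentrated vortices for it. Their solutions move rigidly, and they point out that no global well-posedness result is known for this system. Two questions arise:
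\begin{itemize}
\item[$\bullet$] Which motions, apart from rigid ones, can a flow with swirl keep up for all time?
\item[$\bullet$] Can the Euler equations reproduce arbitrary dynamics in the physical dimension and with the physical metric?
\end{itemize}

The second question belongs to Tao's universality program. Tao \cite{T1,T2} embedded large classes of ODEs in the Euler equations on Riemannian manifolds built for the purpose. Torres de Lizaur \cite{TL} showed that every flow on a closed manifold embeds in this way after a small perturbation, and obtained chaotic solutions in dimension $21$. Cardona, Miranda and Peralta-Salas \cite{CMP} deduced Turing universality. In these works the dimension is high, and the dynamics is encoded in a curved metric.

Much less is known in flat three-dimensional space, where smooth solutions can blow up \cite{ABC}. Gluing compactly supported steady flows gives quasi-periodic solutions \cite{CF,EPT}. Small axisymmetric perturbations of a rigid rotation disperse \cite{GPW}. Unstable manifolds give solutions on a half-line, see \cite{LWZ} and its references. Chaotic invariant sets were recently constructed for the Navier--Stokes equations \cite{NS}, where viscosity is available.

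\subsection{Universality of helical flows with swirl}
Our main result answers the second question in the sense of shadowing, and the first question with it.

\begin{theorem}\label{thm1}
Let $k\ge3$ and $n\ge1$ be integers and let $\ep\in(0,1)$. There exist a compact set $\mathcal K\subset H^k(\Omega)$ of divergence-free helical fields with positive swirl, a number $T>0$, and bounded linear functionals $\ell_1,\dots,\ell_n:L^2(\Omega)\to\C$ with the following properties.
\begin{enumerate}
\item Every solution of \eqref{euler} with initial value in $\mathcal K$ exists for all $t\in\R$ and stays in $\mathcal K$.
\item Let $\Gamma:\R\to[0,1]^n$ be any path with $1$-Lipschitz components. Then there are a solution $\bv$ in $\mathcal K$ and a Lipschitz time change $\sigma$, with $\sigma(0)=0$ and $|\sigma'-1|\le\ep$ a.e., such that
\begin{equation}\label{track}
\Big|\,\big|\ell_l(\bv(Tt))\big|-\Gamma_l(\sigma(t))\Big|\le\ep\qquad\text{for all }t\in\R,\ \ l=1,\dots,n.
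\end{equation}
\end{enumerate}
\end{theorem}

Each $\ell_l$ is a weighted Fourier coefficient of the radial velocity, so $|\ell_l|$ is the amplitude of a helical wave. The set $\mathcal K$, the time scale and the functionals do not depend on $\Gamma$.

\begin{corollary}\label{cor}
{\rm(1)} Let a compact manifold be embedded in $[0,1]^n$, and let it carry a smooth flow with speed at most $1$. Then every complete orbit of this flow is shadowed by an Euler solution in $\mathcal K$, in the sense of \eqref{track}.

{\rm(2)} If $\ep\le1/100$, the Euler flow on $\mathcal K$ has topological entropy at least $\ln2/(3T)$.
\end{corollary}

Every smooth flow on a compact manifold satisfies the assumption of (1) after an embedding and a constant rescaling of time.

\begin{remark}
Theorem \ref{thm1} is a shadowing statement. Unlike \cite{TL}, it does not give an invariant manifold or a conjugacy. The regularity $k$ is arbitrary but finite, and we do not know whether $k=\infty$ is possible. The periodicity in $z$ comes from the symmetry, and we claim nothing about finite energy solutions in $\R^3$.
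\end{remark}

The proof goes as follows. The swirl is transported like a density, and the centrifugal force acts on it like gravity. We take a columnar vortex whose swirl decreases outwards, so that it is unstable as in the Rayleigh--Taylor problem. The instability makes the space-time action convex, and the equations become degenerate elliptic in space and time. They can then be solved on the whole time axis. The helical geometry also produces a gyroscopic term, which neutralizes finitely many waves. We design the swirl profile so that there are exactly $N$ such waves, and so that their amplitudes obey a prescribed chain
\begin{equation}\label{chain}
\mathcal M_j(A):=-(\partial_s-i\omega_j)^2A_j+\lambda_jA_j-|A_j|^2A_j-c_{j-1}A_{j-1}-c_jA_{j+1}=0,
\end{equation}
where $1\le j\le N$ and $A_0=A_{N+1}=0$. Two of the oscillators generate an arbitrary train of pulses. The others filter this train into $n$ independent signals.

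The unstable growth rates accumulate at zero, so there is no spectral gap and no standard centre manifold theorem applies. The linear inverse loses derivatives and has a kernel with only polynomial decay in time. This is enough for a Nash--Moser scheme and for a Schauder argument.

\begin{remark}
Several ideas come from earlier work. An instability was used to construct global solutions by Duchon and Robert \cite{DR}, for vortex sheets. A degenerate elliptic least action problem for Rayleigh--Taylor subsolutions appears in \cite{GHK}. The quantities \eqref{good} are good unknowns in the sense of Alinhac \cite{Al}. The linear theory uses elliptic regularization \cite{KN}, and the iteration is Moser's \cite{Mo}. Amplitude equations of second order in time go back to Pedlosky \cite{Pe}. Realizing ODEs by designing the coefficients of a PDE is familiar from parabolic equations \cite{Po}. Adding a damping that a conservation law later forces to vanish is a classical device in the proof of Lyapunov's centre theorem.
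\end{remark}

Section \ref{s2} derives the action principle, and Section \ref{s3} chooses the vortex. Section \ref{s4} constructs bounded entire solutions of a penalized problem. Section \ref{s5} derives \eqref{chain}. Theorem \ref{thm1} and Corollary \ref{cor} are proved in Section \ref{s6}.

\section{An action principle for helical flows with swirl}\label{s2}

Let $m$ be a large integer and put
\[
x=m\theta+z\in\T,\qquad \zeta=m\theta,\qquad \rho=\frac rm,\qquad \gamma=\frac1{1+\rho^2},\qquad y=\sqrt3\,m\rho^2 .
\]
In the coordinates $(y,x,\zeta)$ we have $\xi=\partial_\zeta$, and the Euclidean metric is
\[
g_1\,dy^2+g_2\,dx^2+\gamma^{-1}(d\zeta-\gamma\,dx)^2,\qquad g_1=\frac1{12\rho^2},\quad g_2=\rho^2\gamma .
\]
The volume form is a constant multiple of $dy\,dx\,d\zeta$. We regard $\gamma,g_1,g_2$ as functions of $y$.

Define $Y:\R\to(0,\infty)$ by $Y'=(g_2/g_1)^{1/2}(Y)$ and $Y(0)=m/\sqrt3$. At $y=Y(a)$ set
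\[
\hat\gamma=\tfrac43\gamma,\qquad G=4(g_1g_2)^{1/2}=\hat\gamma^{1/2},\qquad\text{so that}\quad Y'=3\rho^2\hat\gamma^{1/2}.
\]
Then $G(0)=Y'(0)=1$. Moreover $\rho$ is comparable to $e^{a/m}$ for $a\le0$ and to $1+a/m$ for $a\ge0$. We write $\av{\cdot}$ for the average in $x$, and $\nabla=(\partial_a,\partial_x)$. An integral without a differential is the integral in $(t,a)\in\R^2$ of the average in $x$.

Let $v(a)>0$ be a decreasing function. The surface on which the swirl equals $v(a)$ will be a graph $y=h(t,x,a)$. Our unknown is $X=(F,U)$, where $F=F(t,x,a)$ has $\av F=0$ and $U=U(t,a)$. We put
\[
h=Y+F_x,\qquad \Psi=-F_t+\int_0^aU\,da,\qquad u=\frac{\Psi_a}{h_a},\qquad w=\Psi_x-uh_x .
\]
If $h(t,x,\cdot)$ is a diffeomorphism onto $(0,\infty)$, then $X$ defines a helical field $\bv$ with components
\begin{equation}\label{vel}
\dot y=-w,\qquad \dot x=u,\qquad \dot\zeta=\gamma(h)(v(a)+u)\qquad\text{at }y=h(t,x,a).
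\end{equation}
Its swirl is $v(a)$. The case $X=0$ is the columnar vortex $\bv=v\gamma\xi$. The action is $\mathcal S(X)=\int\mathcal L$, where
\begin{equation}\label{lag}
\mathcal L=2h_a\big(g_2(h)u^2+g_1(h)w^2\big)-4v\big(\gamma(h)-\gamma(Y)\big)\Psi_a+4vv'\int_Y^h\big(\gamma(y)-\gamma(Y)\big)dy .
\end{equation}
Only its variations $\Xi=(\chi,\chi_0)$, with $\av\chi=0$ and $\chi_0=\chi_0(t,a)$, will be used.

\begin{lemma}\label{lm-euler}
If $X\in C^4$ is critical for $\mathcal S$ under compactly supported variations, then the field \eqref{vel} solves \eqref{euler} in $\{r>0\}$.
\end{lemma}

\begin{proof}
Define $\psi$ by $\psi(t,x,h)=\Psi$. Then $\psi_y=u$ and $\psi_x=w$, so $\bv$ is divergence-free. The identity $h_t+\Psi_x=0$ says that $a$ is transported by $\bv$.

The dual form of $\bv$ is $\alpha+v\,d\zeta$, where $\alpha=(g_2\psi_y-v\gamma)dx-g_1\psi_x\,dy$. Write $\alpha=\alpha^x\,dx+\alpha^a\,da$ and $d\alpha=Q\,dx\wedge da$. The Euler equations say that the material Lie derivative of $\alpha+v\,d\zeta$ is exact. This derivative is $(\partial_t+\mathrm{Lie}_{u\partial_x})\alpha+v\,d\dot\zeta$, a form on the $(x,a)$ cylinder. It is exact if
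\begin{equation}\label{QB}
Q_t+\partial_xQ_1=0,\qquad \partial_t\av{\alpha^x}=0,\qquad\text{where }Q_1=uQ-v'\gamma(h)(u+v).
\end{equation}

Apart from the term $4\int v\gamma(Y)\Psi_a$, the variations of $\mathcal S$ are those of the integral of
\[
4\Big[\tfrac12(g_2\psi_y^2+g_1\psi_x^2)-v\gamma\psi_y-\tfrac12v^2\gamma\Big]
\]
with respect to $dy\,dx\,dt/2\pi$. A variation $\delta h$ at fixed $\Psi$ changes $\psi$ by $-u\,\delta h$ and $v$ by $-v'\delta h/h_a$. Hence
\[
\tfrac14\mathcal S'(X)\Xi=\int\Big[\alpha^x(\chi_0-\chi_{ta})+\alpha^a\chi_{tx}+v\gamma(Y)\chi_0-Q_1\chi_x\Big].
\]
Varying $\chi_0$ gives $\av{\alpha^x}=-v\gamma(Y)$, and therefore $\av Q_t=0$. Varying $\chi$ gives the nonzero Fourier modes of $Q_t+\partial_xQ_1=0$. This proves \eqref{QB}.
\end{proof}

The quadratic part of the second term of \eqref{lag} is $-4v\gamma_y(Y)F_x\Psi_a$. After integration by parts it equals $-\frac12\beta F_tF_x$, with $\beta$ as below, and we make this replacement from now on. The quadratic part of the action is
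\begin{equation}\label{S2}
\frac12\int\Big(G|\nabla F_t|^2+GU^2-\beta F_tF_x+\nu F_x^2\Big),\qquad \beta=4\big(v\gamma_y(Y)\big)',\quad \nu=4vv'\gamma_y(Y).
\end{equation}

\section{Choice of the columnar vortex}\label{s3}

\subsection{The swirl profile}
Let $\beta_0>0$ be a constant. Let $\bar\nu(a)$ be smooth, between $\frac12$ and $2$, and constant for $|a|\ge\sqrt m$. We choose
\begin{equation}\label{prof}
v=\tfrac89\beta_0m^2V,\qquad \frac1V=1+\frac{9\sqrt3}{16\beta_0^2m^3}\int_{-\infty}^a\bar\nu\,Y'\,da .
\end{equation}
Since $\gamma_y=-\gamma^2/(\sqrt3m)$, we obtain
\[
\nu=V^3\hat\gamma^2Y'\bar\nu,\qquad \beta=\beta_0V\hat\gamma^3Y'+\nu/v .
\]
The function $3\rho^2\hat\gamma^4$ has maximum $1$, and $1/V\le1+C\rho^2/m^2$. Therefore, uniformly in $a\in\R$,
\begin{equation}\label{betabd}
0<\beta\,\big(\bar\nu/(G\nu)\big)^{1/2}\le\beta_0+O(m^{-2}).
\end{equation}

We record three further consequences of these formulas. The constants depend only on $\beta_0$ and on bounds for the derivatives of $\bar\nu$.
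\begin{itemize}
\item[(P1)] $G,\beta,\nu$ are bounded, and $G,\nu,Y'\ge C^{-1}e^{-C|a|/m}$. Each of these four functions bounds its own derivatives, up to constants. Also $|G'|\le CG/m$.
\item[(P2)] $\mathcal L+\frac12\beta F_tF_x$ is a smooth function of $a$ and of $(F_x,\nabla F_x,\nabla\Psi)/Y'$. When the latter variables are at most $1/10$, its derivatives of order $j$ are bounded by $C_je^{C|a|/m}$, with $C$ independent of $j$.
\item[(P3)] On $|a|\le2\sqrt m$, as $m\to\infty$, the Lagrangian differs by $o(1)$, with all derivatives, from
\begin{equation}\label{flat}
\mathcal L_\infty=\frac{\Psi_a^2+(h_a\Psi_x-h_x\Psi_a)^2}{2h_a}-\frac{\beta_0}2F_tF_x-\frac{\beta_0}2F_x^2\Psi_a+\frac{\bar\nu}2F_x^2,\qquad h=a+F_x .
\end{equation}
\end{itemize}

\subsection{A single well}
Fix a smooth even function $\varphi_1>0$ with $\|\varphi_1\|_{L^2}=1$, equal to a multiple of $e^{-|a|}$ for $|a|\ge1$. Fix a nonzero function $0\le\Phi_0\in C_c^\infty(-1,1)$. For small $\kappa>0$ put
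\begin{gather*}
\varphi=\kappa^{1/2}\varphi_1(\kappa a),\qquad \Phi=\kappa^{1/2}\Phi_0(\kappa a),\qquad W=\varphi''/\varphi,\qquad \lambda_0=\|\varphi'\|_{L^2}^2,\\
\beta_0=2+2\lambda_0,\qquad \nu_*=1+2\lambda_0+W .
\end{gather*}
Then $|W|+\lambda_0\le C\kappa^2$. For $|a|\ge1/\kappa$ we have $W=\kappa^2$, and we denote the value of $\nu_*$ there by $\nu_\infty$.

Take $\bar\nu=\nu_*$ in \eqref{flat}. On waves $F_x=E(a)e^{i(x+\tau t)}+\mathrm{c.c.}$, the quadratic action per unit time is $(\sH_*(\tau)E,E)$, where
\[
\sH_*(\tau)=\tau^2(1-\partial_a^2)-\beta_0\tau+\nu_* .
\]
The operator $\sH_*(1)=-\partial_a^2+W$ has ground state $\varphi$ with eigenvalue $0$. By scaling, its spectral gap is $c\kappa^2$.

Let $X^{\mathsf z}$ be the wave $F_x=\mathsf z\varphi e^{i(x+t)}+\mathrm{c.c.}$, $U=0$, for $\mathsf z\in\C$. Let $\mathcal S_j$ be the part of degree $j$ of the action of \eqref{flat} per unit time. Define the number $\mathcal W$ by
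\begin{equation}\label{Wdef}
\mathcal W|\mathsf z|^4=\mathcal S_4(X^{\mathsf z})+\min_{\Xi}\Big(\mathcal S_2(\Xi)+\mathcal S_3'(X^{\mathsf z})\Xi\Big).
\end{equation}
The minimum is over $\Xi=(\chi,\chi_0(a))$, with $\chi$ a second harmonic in $x+t$. The form $\mathcal S_2$ is coercive on these $\Xi$, because the operator acting on the second harmonic is $\sH_*(1)+3$.

\begin{lemma}\label{lm-well}
For sufficiently small $\kappa$ the following hold.
\begin{itemize}
\item[(a)] $\sH_*(\tau)\ge\frac12(\tau-1)^2$ for all $\tau\in\R$.
\item[(b)] There are $M,c>0$ such that, for all real $\phi,\eta$ with zero average in $x$,
\[
\int_\R\av{|\nabla\phi|^2+\beta_0\phi\eta+\nu_*\eta^2}\,da+2M\Big|\int_\R\Phi\av{e^{-ix}\eta}\,da\Big|^2\ge c\int_\R\av{|\nabla\phi|^2+\eta^2}\,da .
\]
\item[(c)] $\mathcal W<0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We have
\[
\sH_*(\tau)=\tau^2\sH_*(1)+(\tau-1)^2(1-W)-2(\tau-1)(W+\lambda_0).
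\]
For $|\tau|\le\frac12$ the claim follows at once. Let $|\tau|\ge\frac12$. Since $((W+\lambda_0)\varphi,\varphi)=0$, the last term contributes at most $C\kappa^2|\tau-1|\|E\|\|E^\perp\|$, where $E^\perp$ is the part of $E$ orthogonal to $\varphi$. This is at most $\tau^2(\sH_*(1)E,E)+C\kappa^2(\tau-1)^2\|E\|^2$.

(b) Put $\tilde\eta=\eta+\beta_0\phi/(2\nu_*)$ and note that $1-\beta_0^2/(4\nu_*)=W+O(\kappa^4)$. The harmonics of order at least two are then clearly coercive. On the first harmonic, the unpenalized form is twice
\[
(\sH_*(1)\phi,\phi)+O(\kappa^4)\|\phi\|^2+\|\nu_*^{1/2}\tilde\eta\|^2 .
\]
Since $(\Phi,\varphi)>0$ is independent of $\kappa$, we have $(\sH_*(1)\phi,\phi)\ge c\kappa^2\|\phi\|^2-C\kappa^2|(\Phi,\phi)|^2$. If $(\Phi,\eta)=0$, then $|(\Phi,\phi)|\le C(\kappa^2\|\phi\|+\|\tilde\eta\|)$. So the form is coercive on this hyperplane, and a large $M$ makes it coercive everywhere.

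(c) Let $U=0$, and let $F_x=\eta$ be a function of $x+t$ and $a$. Up to a derivative,
\[
\mathcal L_\infty=\frac{\eta_a^2+\eta_x^2}{2(1+\eta_a)}+\frac{W-1}2\eta^2 .
\]
Insert $\eta=\epsilon\varphi\cos x+\epsilon^2\psi\cos2x$. The coefficient of $\epsilon^4$ in the action is
\[
\int_\R\Big[\tfrac14\big(\psi'^2+(3+W)\psi^2\big)-\tfrac38\varphi'^2\psi'-\tfrac34\varphi\varphi'\psi+\tfrac1{16}\big(3\varphi'^4+\varphi^2\varphi'^2\big)\Big]da .
\]
For $\psi=\frac12\varphi\varphi'$ this equals $-\frac18\int\varphi^2\varphi'^2+O(\kappa^3)$. Since $\int\varphi^2\varphi'^2$ is a positive multiple of $\kappa$, the minimum in \eqref{Wdef} is negative for small $\kappa$.
\end{proof}

We now fix $\kappa$ and $M$. Let $\Theta\in C_c^\infty(\R;[0,1])$ be even and equal to $1$ on $[-\tau_0,\tau_0]$. The number $\tau_0\ge2$ is fixed in Lemma \ref{lm-coer}. We also write $\Theta$ for the multiplier $\Theta(D)$, where $D=-i\partial_t$.

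\subsection{A chain of wells}
Fix the parameters $N$, $\omega_j,\lambda_j\in\R$ and $c_j>0$ of \eqref{chain}. Let $K$ be the symmetric tridiagonal matrix with $K_{jj}=\omega_j^2+\lambda_j$ and $K_{j,j+1}=-c_j$. We take
\[
\bar\nu=\nu_\infty+\sum_{j=1}^N(\nu_j-\nu_\infty)(a-a_j),\qquad \Phi_j=\Phi(a-a_j),\qquad \Pi_j\eta=\int_\R\Phi_j\av{e^{-ix}\eta}\,da .
\]
Here $0=a_1<\dots<a_N$, and $\nu_j-\nu_*$ is small and supported in $|a|\le2/\kappa$.

Put $\sH(\tau)=\tau^2(G-\partial_aG\partial_a)-\beta\tau+\nu$, and define $N\times N$ matrices by
\begin{equation}\label{Sdef}
\mathsf R_{ij}(\tau)=\Big(\Phi_i,\big(\sH(\tau)+M\Theta(\tau)^2{\textstyle\sum_l}\Phi_l\otimes\Phi_l\big)^{-1}\Phi_j\Big),\qquad S=\mathrm{Id}-M\Theta^2\mathsf R .
\end{equation}
Let $S^\infty$ denote the same matrix with $(G,\beta,\nu)$ replaced by $(1,\beta_0,\bar\nu)$. Let $S_*$ denote its scalar version for the single well $\nu_*$. For $\tau\ne1$,
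\[
S_*=\big(1+M\Theta^2(\Phi,\sH_*^{-1}\Phi)\big)^{-1}>0 .
\]
Near $\tau=1$, $S_*$ is a smooth positive multiple of the lowest eigenvalue of $\sH_*(\tau)$. By Lemma \ref{lm-well}(a), $S_*(\tau)=s_*(\tau-1)^2+O(|\tau-1|^3)$ with $s_*>0$.

\begin{lemma}\label{lm-chain}
For small $\delta>0$ there are $\nu_j=\nu_*+O(\delta)$ and $a_j$, with $a_{j+1}-a_j=\frac2\kappa|\ln\delta|+O(1)$, such that
\begin{equation}\label{Sexp}
S^\infty(1)=s_*\delta^2\big(K+o(1)\big),\qquad (S^\infty)'(1)=-2s_*\delta\big(\operatorname{diag}(\omega_j)+o(1)\big).
\end{equation}
Lemma \ref{lm-well}(b) holds, uniformly in $\delta$, with $\bar\nu$ in place of $\nu_*$ and with the penalty $2M|\Pi\eta|^2$.
\end{lemma}

\begin{proof}
The last statement follows from a partition of unity $\sum\zeta_j^2=1$ that separates the wells and has $\zeta_j'=o(1)$.

We first tune one well. Let $\varphi_\tau$ be the normalized ground state of $\sH_*(\tau)$, and let $\dot\varphi=\partial_\tau\varphi_\tau|_{\tau=1}$. Adding a small function $q$ to $\nu_*$ changes the lowest eigenvalue by $\int q\varphi_\tau^2$ to first order. We have $\sH_*(1)\dot\varphi=2(\varphi''+\lambda_0\varphi)$, which does not vanish for $1/\kappa<|a|<2/\kappa$. So $\varphi^2$ and $\varphi\dot\varphi$ are linearly independent on that set. By the inverse function theorem, a two-parameter family of smooth $q$ prescribes the value and the derivative of the scalar symbol at $\tau=1$. We choose $\nu_j$ so that they equal $s_*\delta^2K_{jj}$ and $-2s_*\delta\omega_j$.

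At $\tau=1$ the flat operator in \eqref{Sdef} is $\sH_\infty+\sum_l\mathsf W_l$. Here $\sH_\infty=\kappa^2-\partial_a^2$, and $\mathsf W_l=(\nu_l-\nu_\infty)(a-a_l)+M\Phi_l\otimes\Phi_l$ is localized in the $l$-th well. Let $u_j=(\sH_\infty+\mathsf W_j)^{-1}\Phi_j$. For an unperturbed well, $u_j$ is a translate of $\varphi/(M(\Phi,\varphi))$. Hence $u_j=(c_\infty+O(\delta))e^{-\kappa|a-a_j|}$ outside the $j$-th well, with $c_\infty>0$. In every other well $u_j=O(\delta^2)$. Two applications of the resolvent identity give
\[
\mathsf R_{ij}=(\Phi_i,u_j)-\sum_{l\ne j}(u_i,\mathsf W_lu_j)+O(\delta^4).
\]
So the diagonal entries are the single-well values up to $O(\delta^4)$. For $i\ne j$, evaluating a Wronskian gives
\[
\mathsf R_{ij}=(\sH_\infty u_i,u_j)+O(\delta^4)=2\kappa\big(c_\infty^2+O(\delta)\big)e^{-\kappa|a_i-a_j|}+O(\delta^4).
\]
We define the positions by $2M\kappa c_\infty^2e^{-\kappa(a_{j+1}-a_j)}=s_*c_j\delta^2$. This gives the first formula in \eqref{Sexp}.

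For $\tau$ in a small complex disc about $1$, the single-well solutions decay at rate at least $3\kappa/4$. So $S^\infty$ differs there from the diagonal matrix of single-well symbols by $O(\delta^{3/2})$. Cauchy's estimate gives the second formula.
\end{proof}

From now on $\delta$ is small and $m\ge m(\delta)$, where $m(\delta)$ grows sufficiently fast as $\delta\to0$. In particular the wells lie in $|a|\le\sqrt m$. Constants are independent of $\delta$ and $m$ unless stated otherwise, and $o(1)$ refers to $\delta\to0$.

\section{Bounded entire solutions of a penalized problem}\label{s4}

Fix a smooth $\varrho\ge0$ with $\varrho=0$ on $[-1,1]$ and $\varrho(a)=|a|$ for $|a|\ge2$. For $t_0\in\Z$ put
\[
\sw_l=e^{l\varrho(a/m)},\qquad \|X\|_{j,l;t_0}=\|\sw_lX\|_{H^j((t_0,t_0+1)\times\T\times\R)},\qquad \|X\|_{j,l}=\sup_{t_0}\|X\|_{j,l;t_0}.
\]
The letter $d$ denotes a loss of derivatives and of weight. It is enlarged finitely many times, and it never depends on $j$ or $l$.

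Let $\mathcal B_X$ be the second variation at $X$ of
\[
\mathcal S(X)+M\int_\R|\Theta\Pi F_x|^2dt ,
\]
and let $\sL_X$ be the corresponding symmetric operator. For $\Xi=(\chi,\chi_0)$, with $u$ computed from $X$, put
\begin{equation}\label{good}
\begin{gathered}
p=-\chi_{ta}-u\chi_{xa}+\chi_0,\qquad q=-\chi_{tx}-u\chi_{xx},\\
Z(\Xi)=\big(G^{1/2}p,\ G^{1/2}q,\ G^{1/2}\chi_t,\ \nu^{1/2}\chi_x\big).
\end{gathered}
\end{equation}

\subsection{Convexity of the action}

\begin{lemma}\label{lm-coer}
There are $d,\tau_0,\ep_0,c$ such that, if $\|X\|_{d,d}\le\ep_0$, then
\begin{equation}\label{form}
\mathcal B_X(\Xi,\Xi)=\int\Big(G(p^2+q^2)-\beta\chi_t\chi_x+\nu\chi_x^2+Z\cdot\mathcal A(X)Z\Big)+2M\int_\R|\Theta\Pi\chi_x|^2dt ,
\end{equation}
where the matrix $\mathcal A(X)$ satisfies $\|\mathcal A(X)\|_{C^j}\le C_j\|X\|_{j+d,d}$. Moreover,
\begin{equation}\label{coer}
\mathcal B_X(\Xi,\Xi)\ge c\|Z(\Xi)\|_{L^2}^2 .
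\end{equation}
\end{lemma}

\begin{proof}
Along $X+\epsilon\Xi$, the coefficient of $\epsilon^2$ in $h_a(g_2u^2+g_1w^2)$ is
\begin{align*}
&\frac{g_2p^2}{h_a}+g_1h_a\Big(q-\frac{h_xp}{h_a}\Big)^2+2g_1w(\chi_{xa}q-\chi_{xx}p)+\tfrac12h_a\chi_x^2(g_2''u^2+g_1''w^2)\\
&\quad+\chi_x\Big[g_2'(u^2\chi_{xa}+2up)+g_1'\big(w^2\chi_{xa}+2w(h_aq-h_xp)\big)\Big].
\end{align*}
We remove the derivatives of $\chi_x$ by integration by parts. Since $q_a-p_x=u_x\chi_{xa}-u_a\chi_{xx}$, for any function $b$ we have
\begin{gather*}
\int b(\chi_{xa}q-\chi_{xx}p)=\int\Big[\chi_x(b_xp-b_aq)+\tfrac12\chi_x^2\big((bu_x)_a-(bu_a)_x\big)\Big],\\
\int b\chi_x\chi_{xa}=-\tfrac12\int b_a\chi_x^2 .
\end{gather*}
What remains of the second term of \eqref{lag} has the form $b(a,F_x)\Psi_a$ with $b=O(F_x^2)$. The variation of $\Psi_a$ is $p+u\chi_{xa}$, so this term is treated in the same way. The third term contributes a multiple of $\chi_x^2$. Now \eqref{form} follows from \eqref{S2}, (P1), (P2) and Moser's composition estimates.

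To prove \eqref{coer}, put $\phi=-\chi_t-u\chi_x+\av{u\chi_x}$. Then $\av\phi=0$, and
\[
\phi_x=q-u_x\chi_x,\qquad \phi_a=p-\av p-u_a\chi_x+\av{u_a\chi_x}.
\]
Hence $\|Z\|_{L^2}^2$ is equivalent to $\int(G|\nabla\phi|^2+G\av p^2+\nu\chi_x^2)$. Up to $O(\ep_0)\|Z\|_{L^2}^2$, the first integral in \eqref{form} equals
\[
\int\big(G|\nabla\phi|^2+G\av p^2+\beta\phi\chi_x+\nu\chi_x^2\big).
\]
Since $\partial_t\Pi\chi_x=i\Pi\chi_t$, removing $\Theta$ from the penalty changes it by at most $C\tau_0^{-2}\|Z\|_{L^2}^2$.

We can now argue at each fixed time. Put
\[
\hat\phi=G^{1/2}\phi,\qquad \hat\eta=(\nu/\bar\nu)^{1/2}\chi_x,\qquad \eta=\frac{\beta\chi_x}{\beta_0G^{1/2}} .
\]
Then $\beta\phi\chi_x=\beta_0\hat\phi\eta$ and $\nu\chi_x^2=\bar\nu\hat\eta^2$. By \eqref{betabd}, $|\eta|\le(1+o(1))|\hat\eta|$. By (P3), $\Pi\eta=\Pi\chi_x+o(1)\|\hat\eta\|$. Apply the inequality of Lemma \ref{lm-chain} to $(\hat\phi,\eta)$, with a constant $c<1$. Up to relative errors $o(1)$, it bounds the form, without the term $G\av p^2$, from below by
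\[
\int_\R\av{c|\nabla\hat\phi|^2+\bar\nu\hat\eta^2-(1-c)\bar\nu\eta^2}\,da\ge(c-o(1))\int_\R\av{|\nabla\hat\phi|^2+\bar\nu\hat\eta^2}\,da .
\]
Taking $\tau_0$ large and $\ep_0$ small proves \eqref{coer}.
\end{proof}

\subsection{The linear problem}

\begin{proposition}\label{pp-lin}
There is $d$ with the following property. Given $J$ and $L$, let $\ep_0$ and $\delta$ be small enough. Suppose that $\|X\|_{d,d}\le\ep_0$ and that $\|X\|_{j,d}<\infty$ for all $j$. Let $3\le j\le J$, $0\le l\le L$ and $\|f\|_{j+d,l+d}<\infty$. Then $\sL_X\Xi=f$ has a unique solution with $\|\Xi\|_{3,0}<\infty$, and
\begin{equation}\label{tame}
\|\Xi\|_{j,l;t_0}\le C\sum_{t_1\in\Z}\frac{\|f\|_{j+d,l+d;t_1}+\|X\|_{j+d,d}\|f\|_{d,l+d;t_1}}{(1+|t_0-t_1|)^{10}} .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1. Uniqueness.} Suppose that $\sL_X\Xi=0$, that $\Xi$ has polynomial growth, and that $R^{-1}\|\Xi\|_{H^2(|t|<R)}\to0$ as $R\to\infty$. Let $\zeta_R=\zeta_1(t/R)$, where $\zeta_1$ is a cutoff supported in $[-2,2]$. The form is symmetric, and its local part has first order in $\partial_t$. The kernel of $\Theta$ decays rapidly. Hence
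\[
\mathcal B_X(\zeta_R\Xi,\zeta_R\Xi)=\mathcal B_X(\zeta_R\Xi,\zeta_R\Xi)-\mathcal B_X(\Xi,\zeta_R^2\Xi)\le CR^{-2}\|\Xi\|_{H^2(|t|<3R)}^2+o_R(1).
\]
The right side tends to zero. By \eqref{coer}, $Z(\Xi)=0$, and so $\Xi=0$. The same argument applies to an average of operators $\sL_X$ with $\|X\|_{d,d}\le\ep_0$, and to the flat single-well operator.

\textbf{Step 2. Global Sobolev estimates.} Assume that $f$ is square integrable in $t$, with its derivatives and weights. We have
\[
\sw_l\,Z(\sw_l^{-1}\Xi)=Z(\Xi)+\frac{\sw_l'}{\sw_l}\big(G^{1/2}(\chi_t+u\chi_x),0,0,0\big),
\]
and $\sw_l=1$ on the wells. So the conjugated form $\mathcal B_X(\sw_l^{-1}\cdot,\sw_l\cdot)$ equals $\int Z(\cdot)\cdot\mathcal A_lZ(\cdot)$ plus the penalty, where $\|\mathcal A_l\|_{C^j}\le C(1+\|X\|_{j+d,d})$. It differs from $\mathcal B_X$ by $O(l/m)$, so it is still coercive. It therefore suffices to treat this conjugated form, with right side $f$ replaced by $\sw_lf$.

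Add $\epsilon$ times the scalar product of $H^2\times L^2$ to the form. The Lax--Milgram lemma gives a solution $\Xi$. For smooth $f$, difference quotients show that $\Xi\in H^\infty$. The added term commutes with derivatives and has a good sign, so we omit it from the estimates.

Since $\chi=\partial_x^{-1}\chi_x$ and $\chi_0=\av p+\av{u\chi_{xa}}$, an integration by parts gives
\begin{equation}\label{dual}
|(f,\Xi)|\le C\|\sw_df\|_{H^1}\|Z(\Xi)\|_{L^2}.
\end{equation}
This bounds $\|Z\|_{L^2}$, where $Z=Z(\Xi)$. For a multi-index $\alpha$ in $(t,x,a)$ with $|\alpha|=j\ge1$, we test with $(-1)^j\partial^{2\alpha}\Xi$. Put
\[
\mathcal R_j=\|Z\|_{H^{j-1}}+\ep_0\|Z\|_{H^j}+\|X\|_{j+d,d}\|Z\|_{L^2}.
\]
There are four kinds of commutators.
\begin{itemize}
\item Derivatives that fall on $G^{1/2}$, $\nu^{1/2}$ or $\mathcal A_l$ give errors at most $C\mathcal R_j$, by (P1) and Moser's product estimates.
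\item Commuting $\partial^\alpha$ with $Z$ on the solution produces $G^{1/2}[\partial^\alpha,u]\nabla\chi_x$. Each term has at least one derivative on $u$ and at most $j$ derivatives on $\chi_x$. As $\chi_x$ is a weighted component of $Z$, and the decay of $u$ absorbs the weight, its norm is at most $C\mathcal R_j$.
\item Commuting $\partial^\alpha$ with $Z$ on the test function produces $([\partial^\alpha,u]\mathbf z,\nabla\partial^\alpha\chi_x)$, where $\mathbf z$ consists of the first two components of $G^{1/2}\mathcal A_l^tZ$. We move $\nabla$ to the left. Each term again has at least one derivative on $u$ and at most $j$ on $\mathbf z$. The result is at most $C\mathcal R_j\|Z(\partial^\alpha\Xi)\|_{L^2}$.
\item The penalty is smoothing in all variables and contributes $O(\|Z\|_{L^2}^2)$.
\end{itemize}
By coercivity and \eqref{dual}, $\|Z\|_{H^j}\le C(\mathcal R_j+\|\sw_df\|_{H^{j+1}})$. We absorb $\ep_0\|Z\|_{H^j}$, and we absorb $\|Z\|_{H^{j-1}}$ by interpolation. This is where $\ep_0$ depends on $J$. We then recover $\Xi$ from $Z$ and let $\epsilon\to0$. In the original variables,
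\begin{equation}\label{global}
\|\sw_l\Xi\|_{H^j}\le C\big(\|\sw_{l+d}f\|_{H^{j+d}}+\|X\|_{j+d,d}\|\sw_{l+d}f\|_{H^d}\big).
\end{equation}

\textbf{Step 3. Decay in time.} We have
\[
\sL_X((t-t_1)\Xi)=(t-t_1)f+[\sL_X,t]\Xi .
\]
The commutator is a differential operator with tame coefficients, plus a convolution in $t$ with a rapidly decaying kernel. By Step 1, $(t-t_1)\Xi$ coincides with the solution that Step 2 gives for this right side. Repeating this ten times, we see that \eqref{global} holds with the factor $(1+|t-t_1|^2)^5$ on both sides, for a larger $d$. Finally, decompose a general $f$ by a partition of unity on unit time intervals and sum the solutions. This gives \eqref{tame}.
\end{proof}

\subsection{The nonlinear problem}
Given $g\in L^\infty(\R;\C^N)$, we consider the equation
\begin{equation}\label{pen}
\mathcal S'(X)\Xi=2\Re\int_\R\overline{\Theta f}\cdot\Pi\chi_x\,dt\quad\text{for all }\Xi,\qquad f:=g-M\Theta\Pi F_x .
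\end{equation}
If $f=0$, then $X$ is critical for $\mathcal S$. We write \eqref{pen} as $\sL_0X+\mathcal N(X)=\mathbf g$. The source $\mathbf g$ is linear in $\Theta g$. The operator $\mathcal N=\mathcal N_2+\mathcal N_3+\cdots$ is local and at least quadratic. Define
\begin{equation}\label{hier}
\begin{gathered}
X_1=\sL_0^{-1}\mathbf g,\qquad X_2=-\sL_0^{-1}\mathcal N_2(X_1,X_1),\\
X_3=-\sL_0^{-1}\big(2\mathcal N_2(X_1,X_2)+\mathcal N_3(X_1,X_1,X_1)\big).
\end{gathered}
\end{equation}

\begin{proposition}\label{pp-nl}
Fix large integers $k_1,L$ and a constant $C_0$. If $\delta$ is small and $\|g\|_{L^\infty}\le C_0\delta$, then \eqref{pen} has a solution with
\begin{equation}\label{taylor}
\|X\|_{k_1,L}\le C\delta,\qquad \|X-X_1-X_2-X_3\|_{k_1,L}\le C\delta^4 .
\end{equation}
It is the only solution with $\|X\|_{d,d}\le\ep_0$.
\end{proposition}

\begin{proof}
The difference of two solutions is annihilated by an average of the operators $\sL_X$. So uniqueness follows from Step 1 above.

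By (P2),
\[
\|\mathcal N(X)\|_{j,2L-d}\le C\|X\|_{d,L}\|X\|_{j+d,L},
\]
and the derivatives of $\mathcal N$ satisfy the analogous bounds. For $L\ge2d$ the gain of weight compensates the loss of weight in \eqref{tame}. We fix such an $L$ and omit it from the norms. Put
\[
\mathcal F(X)=X+\sL_0^{-1}\mathcal N(X)-X_1 .
\]
A right inverse of $\mathcal F'(X)$ is $\mathcal Q(X)f=f-\sL_X^{-1}\mathcal N'(X)f$.

Fix a large integer $k_2$. After enlarging $d$, for $\|X\|_{k_2+2d}\le\ep_0$ and $j$ in any fixed finite range above $k_2$, we have
\begin{gather*}
\|\mathcal F(X)\|_j\le C(\delta+\|X\|_{j+d}),\qquad \|\mathcal Q(X)f\|_j\le C(\|f\|_{j+d}+\|X\|_{j+d}\|f\|_{k_2+d}),\\
\|\mathcal F'(X)\Xi\|_{k_2+d}\le C\|\Xi\|_{k_2+2d},\qquad \|\mathcal F''(X)[\Xi,\Xi]\|_{k_2+d}\le C\|\Xi\|_{k_2+2d}^2 .
\end{gather*}
Put $J=k_2+23d$. Let $\Sigma_\vartheta$ be convolution at scale $1/\vartheta$ with a smooth compactly supported kernel of integral one, whose moments of orders $1,\dots,J$ vanish. Starting from $X^0=0$, define
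\[
X^{i+1}=X^i-\Sigma_{\vartheta_i}\mathcal Q(X^i)\mathcal F(X^i),\qquad \vartheta_{i+1}=\vartheta_i^{3/2},\qquad \vartheta_0^{-10d}=C\delta .
\]
The quantities $r_i=\|\mathcal F(X^i)\|_{k_2+d}$ and $h_i=\delta+\|X^i\|_{J+2d}$ satisfy
\[
h_{i+1}\le C\vartheta_i^{2d}h_i,\qquad r_{i+1}\le C\vartheta_i^{4d}r_i^2+C\vartheta_i^{-21d}h_i .
\]
By induction, $h_i\le\vartheta_i^{5d}$, $r_i\le\vartheta_i^{-10d}$ and $\|X^{i+1}-X^i\|_{k_2+2d}\le C\vartheta_i^{-8d}$. So the iterates stay in the admissible ball. They converge to a zero $X$ of $\mathcal F$ with $\|X\|_{k_2+2d}\le C\delta^{4/5}$.

Substitute $X=X_1-\sL_0^{-1}\mathcal N(X)$ into itself four times. Each substitution costs $d$ derivatives, so \eqref{taylor} follows if $k_2$ is large compared with $k_1$.
\end{proof}

\begin{lemma}\label{lm-phys}
Given $k$, take $k_1$ and $L$ large enough, and fix $\delta$ and $m$. The solutions of Proposition \ref{pp-nl} with $f=0$ define global solutions of \eqref{euler} in $\Omega$. These take values in one compact subset of $H^k(\Omega)$, and $\partial_t\bv$ is uniformly bounded in $H^k(\Omega)$.
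\end{lemma}

\begin{proof}
Near the axis $V$ is a smooth function of $r^2$. At infinity the columnar vortex and its derivatives are $O(r^{-3})$. So this vortex belongs to $H^\infty(\Omega)$.

By \eqref{taylor}, $h(t,x,\cdot)$ is a diffeomorphism onto $(0,\infty)$. Express the difference between $\bv$ and the vortex as a function of $t$, $x$ and $\tilde a=Y^{-1}(y)$. Its derivatives up to order $k+3$ are $O(e^{-(L-C)|\tilde a|/m})$, with constants depending on $m$. Each Cartesian derivative costs at most a factor $Ce^{|\tilde a|/m}$. For large $L$, the difference is therefore $C^{k+2}$ across the axis and decays exponentially as $r\to\infty$, uniformly in $t$. The equations hold on the axis by Lemma \ref{lm-euler} and continuity. Rellich's theorem gives the compactness.
\end{proof}

\section{Reduction to the chain of oscillators}\label{s5}

Define
\begin{align*}
H(A)&=\sum_j\Big(\tfrac12|A_j'|^2-\tfrac12(\omega_j^2+\lambda_j)|A_j|^2+\tfrac14|A_j|^4+c_j\Re(\bar A_jA_{j+1})\Big),\\
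I(A)&=\sum_j\Big(\Im(\bar A_jA_j')-\omega_j|A_j|^2\Big).
\end{align*}
Along any path $A(s)$ we have
\begin{equation}\label{HI}
H'=-\Re\big(\overline{\mathcal M(A)}\cdot A'\big),\qquad I'=-\Re\big(\overline{\mathcal M(A)}\cdot iA\big).
\end{equation}

\begin{proposition}\label{pp-red}
Fix $R_0$ and let $\delta$ be small. Every $A\in W^{2,\infty}(\R;\C^N)$ of norm at most $R_0$ determines a solution $X$ of \eqref{pen}. Define $\ff$ and $B$ by
\[
f=c_*s_*\delta^3e^{it}\,\ff(\delta t),\qquad \Pi F_x=M^{-1}c_*\delta\,e^{it}B(\delta t),
\]
where $c_*>0$ is a fixed constant. There are real functions $\mathcal E(s)$ and $\mathcal I(s)$ such that the following hold, uniformly in $A$ and $s\in\R$.
\begin{itemize}
\item[(a)] $\ff=\mathcal M(A)+\mathbf r$ with $\mathbf r=o(1)$. Also $B=A+o(1)$ and $B'=A'+o(1)$.
\item[(b)] With $\Theta_\delta=\Theta(1-i\delta\partial_s)$,
\[
\mathcal E'=-\Re\big(\overline{\Theta_\delta\ff}\cdot B'\big),\qquad \mathcal I'=-\Re\big(\overline{\Theta_\delta\ff}\cdot iB\big).
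\]
\item[(c)] $\mathcal E=H(A)+o(1)$ and $\mathcal I=I(A)+o(1)$.
\item[(d)] For fixed $\delta$ and $m$, the functions $\mathbf r,\mathcal E,\mathcal I$ are uniformly Lipschitz. They depend continuously on $A$, from $C^1_{\rm loc}$ to $C^0_{\rm loc}$.
\end{itemize}
\end{proposition}

\begin{proof}
\textbf{Step 1. The linear terms.} By \eqref{S2} and \eqref{Sdef}, the part of $f$ that is linear in $g$ is $S(D)g$. By \eqref{tame}, the kernel of $\mathrm{Id}-S(D)$ is $O((1+|t|)^{-10})$. So $S$ is bounded in $C^7$, uniformly in $\delta$ and $m$.

For $\tau\ne0$, the solutions of the equations in \eqref{Sdef} are bounded in $H^1_{\rm loc}$ by \eqref{coer}. Their local weak limits solve the limiting equations and have finite energy. Hence $S\to S^\infty$ near $\tau=1$ as $m\to\infty$, for fixed $\delta$. In the same way $S\to S_*\mathrm{Id}$ as $\delta\to0$. Both limits hold in $C^6$, by the uniform bound. We take $m(\delta)$ so large that \eqref{Sexp} holds for $S$.

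Define the matrix $S_2$ by
\[
S(1+\tau)=\Theta(1+\tau)\big(S(1)+\tau S'(1)\big)+\tau^2S_2(\tau).
\]
Then $S_2$ converges in $C^4$ to the positive scalar $\tau^{-2}S_*(1+\tau)$, and it equals $\tau^{-2}\mathrm{Id}$ for large $|\tau|$. So $\sJ=s_*S_2^{-1}$ is well defined and $\sJ(0)=\mathrm{Id}+o(1)$. The symbol $\sJ-s_*\tau^2\mathrm{Id}$ has fixed compact support and is bounded in $C^4$. Its kernel is therefore $O((1+|t|)^{-4})$. We choose
\[
g=c_*\delta\,e^{it}\,\sJ(D)\big[A(\delta\,\cdot)\big],
\]
and take $X$ from Proposition \ref{pp-nl}.

A convolution whose kernel has bounded first moment acts on a Lipschitz function of $\delta t$ as multiplication by its symbol at $0$, up to $O(\delta)$. Hence
\[
S(D)g=c_*s_*\delta^3e^{it}\Big(-A''+2i\operatorname{diag}(\omega_j)A'+KA+o(1)\Big).
\]
This is the linear part of $\mathcal M$. The term $-A''$ appears exactly, and all other terms are convolutions of $A$ or $A'$ with smooth kernels.

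The component $X_1$ contains only the harmonics $\pm1$ in $x$, and $X_2$ contains only even harmonics. So $\Pi$ annihilates the contribution of $X_2$. The nonlinear part of $\Pi F_x$ and its time derivative are therefore $O(\delta^3)$. Since $\mathsf R(1)=M^{-1}\mathrm{Id}+o(1)$, this proves the statements about $B$.

\textbf{Step 2. The cubic term.} Take any sequence $\delta\to0$, any admissible paths $A$, any times $t_\delta$, and a well $j$. Translate $(t_\delta,a_j)$ to the origin. Along a subsequence, the $j$-th component of $\delta^{-1}\Theta g$ converges locally to $g_0e^{it}$, for a constant $g_0$. The functions $\delta^{-i}X_i$, $i=1,2,3$, are bounded in high norms. By (P3) they converge locally to bounded solutions of \eqref{hier} for the flat single-well Lagrangian. These solutions are unique by Step 1 of Proposition \ref{pp-lin}, so they are functions of $x+t$ and $a$.

The first of them is $X^{\mathsf z}$, with $\mathsf z=g_0/(M(\Phi,\varphi))$. The second is the minimizer in \eqref{Wdef}. Let $f_3e^{it}$ be the limit of the cubic part of $\delta^{-3}f_j$. Test the third-order part of \eqref{pen} with $X^{\mathsf z'}$, which lies in the kernel of $\mathcal S_2$, and average in time. The left side is the derivative of \eqref{Wdef} in the direction $\mathsf z'$. Hence
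\[
4\mathcal W|\mathsf z|^2\Re(\bar{\mathsf z}\mathsf z')=2(\Phi,\varphi)\Re(\bar f_3\mathsf z').
\]
So $f_3=-c_\sharp|g_0|^2g_0$, where $c_\sharp=-2\mathcal WM^{-3}(\Phi,\varphi)^{-4}$. This is positive by Lemma \ref{lm-well}(c). We choose $c_*^2=s_*/c_\sharp$. The cubic part of $\ff_j$ is then $-|A_j|^2A_j+o(1)$. Since the sequences were arbitrary, the error is uniform. With \eqref{taylor}, this proves (a).

\textbf{Step 3. Conservation laws.} Let $\mathbf L=\int_\R\av{\mathcal L}\,da$, regarded as a function of $(F,F_t,U)$ at one time. Put
\[
\mathcal J_1=\mathbf L_{F_t}[F_t-F_x]-\mathbf L,\qquad \mathcal J_2=\mathbf L_{F_t}[F_x].
\]
Test \eqref{pen} with $\zeta(t)(\partial_t-\partial_x)X$ and with $\zeta(t)\partial_xX$, where $\zeta\in C_c^\infty(\R)$. The translation invariance of $\mathcal L$ in $t$ and $x$ gives
\[
\frac{d\mathcal J_1}{dt}=-2\Re\big(\overline{\Theta f}\cdot(\partial_t-i)\Pi F_x\big),\qquad \frac{d\mathcal J_2}{dt}=-2\Re\big(\overline{\Theta f}\cdot i\,\Pi F_x\big).
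\]
Thus (b) holds for
\[
\mathcal E(\delta t)=\frac{M\mathcal J_1(t)}{2c_*^2s_*\delta^4},\qquad \mathcal I(\delta t)=\frac{M\mathcal J_2(t)}{2c_*^2s_*\delta^3}.
\]

We claim that, if two admissible paths agree on $|s-s_0|\le1$, then their values of $\mathcal E(s_0)$ and $\mathcal I(s_0)$ differ by $O(\delta)$. Indeed, the kernel in Step 1 and the kernel in \eqref{tame} are $O((1+|t|)^{-4})$. So the corresponding $X_1,X_2,X_3$ differ by $O(\delta^4)$ near $t=s_0/\delta$. By \eqref{taylor} the same is true of $X$. As $\mathcal J_1$ and $\mathcal J_2$ are at least quadratic in $X$, they differ by $O(\delta^5)$. This proves the claim.

Next, $\ff$ is bounded and $A,A'$ are Lipschitz. By (a), (b) and \eqref{HI}, the increments of $\mathcal E-H$ and $\mathcal I-I$ over intervals of length at most $3$ are therefore $o(1)$.

Given $A$ and $s_0$, multiply $A$ by a cutoff that equals $1$ for $|s-s_0|\le1$ and $0$ for $|s-s_0|\ge2$. This only enlarges $R_0$ by a fixed factor. By the claim, $\mathcal E(s_0)-H(s_0)$ changes by $o(1)$. For the new path, this value is within $o(1)$ of the value at $s_0+3$. That value is $o(1)$, by comparison with the path $A=0$. The same argument applies to $\mathcal I-I$, and (c) follows.

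\textbf{Step 4. Continuity.} The Lipschitz bounds follow from \eqref{taylor}, because $A''$ cancels in $\mathbf r$. If a sequence of admissible paths converges in $C^1_{\rm loc}$, then $\Theta g$ converges locally. The solutions $X$ have subsequences that converge locally in $t$, in a slightly weaker norm. By uniqueness, the limit is the solution that belongs to the limiting path. This proves (d).
\end{proof}

\section{Construction of the global solutions}\label{s6}

\subsection{A generator of pulses}
Take $\omega_1=\omega_2=0$, $\lambda_1=\lambda_2=1$ and $c_1=c$. Let $H_c$ and $I_c$ be the functions $H$ and $I$ for the chain that consists of these two oscillators only. Its real solutions satisfy
\begin{equation}\label{core}
b_1''=b_1-b_1^3-cb_2,\qquad b_2''=b_2-b_2^3-cb_1 .
\end{equation}

\begin{lemma}\label{lm-gen}
There are $c>0$, $E_0\in\R$, numbers $b^-<b^+$, and a compact invariant set $\Lambda\subset\{H_c=E_0\}$ of \eqref{core} with the following properties.
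\begin{itemize}
\item[(a)] $\Lambda$ contains no equilibrium and is hyperbolic within its energy level. On $\Lambda$ we have $b_1,b_2\ge c/2$.
\item[(b)] For every $\Delta\ge1$ and every sequence $\Sigma_i\in[b^-,b^+]$, $i\in\Z$, there are an orbit in $\Lambda$ and times $\hat s_i$, with $\hat s_0=0$, such that
\[
\hat s_{i+1}-\hat s_i=\Delta+O(1),\qquad \int_{\hat s_i}^{\hat s_{i+1}}b_2\,d\hat s=\Delta\Sigma_i+O(1).
\]
The errors are bounded by a constant that depends only on $\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the theorem of Holmes and Marsden \cite{HM}. It concerns a Hamiltonian system made of an oscillator with nonzero frequency and a saddle with a homoclinic loop, joined by a small coupling. If the Melnikov function has a simple zero, then the hyperbolic periodic orbit on the corresponding energy level has a transverse homoclinic orbit.

For $c=0$ take the loop $b_2=\sqrt2\operatorname{sech}s$ and a small even oscillation $b_1$ about $1$, of amplitude $\epsilon$ and with $b_1(0)=1+\epsilon$. Up to sign, the Melnikov function is $\int b_2'(s)b_1(s+s_0)\,ds$. It vanishes at $s_0=0$, and its derivative there is
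\[
2\sqrt2\,\epsilon\int_\R\operatorname{sech}s\,\cos(\sqrt2s)\,ds+O(\epsilon^2)>0 .
\]
So the theorem applies for small $c>0$. By the Smale--Birkhoff theorem \cite{KH}, there is a hyperbolic set $\Lambda$ close to the periodic and homoclinic orbits that is a suspension of the full shift on two symbols. One constant sequence codes the periodic orbit. The other codes a periodic orbit that follows the homoclinic loop once per period, as closely as we wish.

On $\Lambda$ we have $b_1>\frac12$ and $b_2>-\frac12$. Moreover $b_2=\frac12e^{-|\cdot|}*(b_2^3+cb_1)$. Hence $\inf b_2\ge(\inf b_2)^3+c/2$, which forces $\inf b_2\ge c/2$. This proves (a).

Let $b^-$ and $b^+$ be the time averages of $b_2$ on the two periodic orbits. On the first orbit $b_2=O(c)$. The homoclinic orbit converges to it exponentially, uniformly for small $c$. So the integral of $b_2-b^-$ along the homoclinic orbit, over any sufficiently long time interval about the origin, is $\sqrt2\pi+O(c)>0$. Hence $b^+>b^-$, if the second orbit follows the loop closely enough.

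During a block of equal symbols, an orbit is exponentially close to the corresponding periodic orbit away from the ends of the block. So the duration of the block and the integral of $b_2$ over it have their periodic values up to $O(1)$. To obtain (b), use one block of each symbol for every $i$, with lengths in the appropriate proportion.
\end{proof}

The set $\Lambda$ has neutral directions in the complex system, which come from the two conservation laws. We remove them by a feedback.

\begin{lemma}\label{lm-shad}
There are $\mu_0$ and $C$ with the following property. Let $b^0(\hat s)$ be an orbit in $\Lambda$, and let $\Upsilon:\R\to\C^2$ be continuous with $\sup|\Upsilon|\le\mu_0$. Then there are a time change $\hat s(s)$ with $\hat s(0)=0$, and a solution $A_j=b_je^{i\alpha_j}$, $j=1,2$, of
\begin{equation}\label{fb}
A_j''=A_j-|A_j|^2A_j-cA_{3-j}-(H_c-E_0)A_j'-iI_cA_j+e^{i\alpha_2}\Upsilon_j(\hat s(s)),
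\end{equation}
with $\alpha_2(0)=0$ and
\[
|\hat s'-1|+|b-b^0\circ\hat s|+|b'-(b^0)'\circ\hat s|+|\alpha_1-\alpha_2|+|\alpha_1'|+|\alpha_2'|\le C\sup|\Upsilon| .
\]
They depend continuously on $\Upsilon$, for locally uniform convergence.
\end{lemma}

\begin{proof}
Modulo the common phase, \eqref{fb} with $\Upsilon=0$ is a smooth vector field $\mathcal X$ in seven dimensions near $\Lambda$, and $\Lambda$ is invariant. Its linearization along $\Lambda$ splits into a real block and a phase block. The variations of $H_c$ and $I_c$ satisfy
\[
(\delta H_c)'=-|b'|^2\,\delta H_c,\qquad (\delta I_c)'=-|b|^2\,\delta I_c .
\]
Both decay exponentially, because $\Lambda$ is compact and contains no equilibrium.

On $\{\delta H_c=0\}$ the real block is the variational equation of \eqref{core} within the energy level. On $\{\delta I_c=0\}$ the phase block is
\[
\phi'=(b_1^{-2}+b_2^{-2})\,p,\qquad p'=cb_1b_2\,\phi,
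\]
where $\phi=\alpha_1-\alpha_2$ and $p=b_1^2\alpha_1'$. This system is uniformly hyperbolic, since $(\phi p)'\ge c'(\phi^2+p^2)$ with $c'>0$.

Let $\mathbf x_0(\hat s)$ be the given orbit. On the real tangent space of the energy level, let $\mathsf P(\mathbf y)$ be the coefficient of $\mathcal X(\mathbf x_0)$ in the hyperbolic splitting. Extend $\mathsf P$ by zero on a continuous complement. We seek the solution in the form $\mathbf x_0+\mathbf y$, with $ds/d\hat s=1-\mathsf P(\mathbf y)$. Then
\[
\frac{d\mathbf y}{d\hat s}=D\mathcal X(\mathbf x_0)\mathbf y-\mathsf P(\mathbf y)\mathcal X(\mathbf x_0)+O(|\mathbf y|^2+|\Upsilon|).
\]
The new linear term makes the flow direction contract at rate $1$. The linear part is block triangular with bounded coefficients, and each diagonal block has an exponential dichotomy. So it has a bounded inverse on bounded functions, uniformly over the orbits in $\Lambda$.

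The contraction principle gives a unique small solution, with $|\mathbf y|\le C\sup|\Upsilon|$. Continuity in $\Upsilon$ follows from uniqueness and the Arzel\`a--Ascoli theorem. Finally, $\alpha_2'$ is a smooth function of the reduced variables that vanishes on $\Lambda$, and we recover $\alpha_2$ by integration.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
We choose, in this order, a large $T_1$, a large $R$, a small $\mu$, a small $\delta$ and a large $m$. None of these choices depends on $\Gamma$.

\textbf{Step 1. The filters.} Let $N=2n+3$. For $3\le j\le N$ take
\[
\omega_j=\frac1{3R},\qquad \lambda_j=\frac1{R^2},\qquad c_{j-1}=\frac\mu{R^2}.
\]
Put $\hat A_j(t)=\mu^{-j}A_{j+2}(Rt)$ for $j\ge0$, and $\mathcal P=1-(\partial_t-i/3)^2$. For $1\le j\le2n+1$,
\begin{equation}\label{filt}
\mu^{-j}R^2\mathcal M_{j+2}(A)=\mathcal P\hat A_j-\hat A_{j-1}-\mu^2\hat A_{j+1}-R^2\mu^{2j}|\hat A_j|^2\hat A_j .
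\end{equation}
The symbol $(1+(\omega-\frac13)^2)^{-1}$ of $\mathcal P^{-1}$ takes distinct nonzero values at the integers $-n,\dots,n$. By interpolation, there are numbers $q_{lj}$ such that the symbol of $\sum_{j=1}^{2n+1}q_{lj}\mathcal P^{-j}$ equals $1$ at $\omega=l$ and $0$ at the other integers in $[-n,n]$. Let $k_l$ be the kernel of this operator. Both $k_l$ and $k_l'$ decay exponentially.

Given $\Gamma$, define the signal
\[
\Sigma(t)=b^-+(b^+-b^-)\Big(\frac12+\frac1{2n}\sum_{l=1}^n\Gamma_l(t/T_1)\cos lt\Big)\in[b^-,b^+].
\]
Then
\begin{equation}\label{demod}
(k_l*\Sigma)(t)=\frac{b^+-b^-}{4n}\,\Gamma_l(t/T_1)\,e^{ilt}+O(T_1^{-1}).
\end{equation}
Let $b^0$ be the orbit given by Lemma \ref{lm-gen}(b) for $\Delta=\sqrt R$ and $\Sigma_i=\Sigma(i/\sqrt R)$.

\textbf{Step 2. A fixed point.} Let $\mathcal C$ be the set of continuous functions
\[
(\Upsilon_1,\Upsilon_2,\hat\Upsilon_1,\dots,\hat\Upsilon_{2n+1}):\R\to\C^N
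\]
whose components are bounded by $\mu$. We give it the topology of locally uniform convergence. An element of $\mathcal C$ determines $A_1$ and $A_2$ by Lemma \ref{lm-shad}. It determines the other components as the bounded solutions of $\mathcal P\hat A_j=\hat A_{j-1}+\hat\Upsilon_j$. The path $A$ is bounded in $W^{2,\infty}$ independently of $\delta$, so Proposition \ref{pp-red} applies.

We want to achieve
\begin{equation}\label{target}
\ff_j=(\mathcal E-E_0)A_j'+i\,\mathcal IA_j\quad(j=1,2),\qquad \ff_j=0\quad(j\ge3).
\end{equation}
By \eqref{fb} and \eqref{filt}, this is equivalent to
\begin{align*}
e^{i\alpha_2}\Upsilon_1\circ\hat s&=\mathbf r_1-(\mathcal E-H_c)A_1'-i(\mathcal I-I_c)A_1,\\
e^{i\alpha_2}\Upsilon_2\circ\hat s&=\mathbf r_2-(\mathcal E-H_c)A_2'-i(\mathcal I-I_c)A_2-c_2A_3,\\
\hat\Upsilon_j&=\mu^2\hat A_{j+1}+R^2\mu^{2j}|\hat A_j|^2\hat A_j-R^2\mu^{-j}\mathbf r_{j+2}(R\,\cdot).
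\end{align*}
We have $H-H_c=O(\mu^2)$ and $I-I_c=O(\mu^2)$. By Proposition \ref{pp-red}(a) and (c), all the right sides are at most $C_R\mu^2+o(1)$. For small $\mu$, and then small $\delta$, these equations therefore define a map of $\mathcal C$ into itself. By Proposition \ref{pp-red}(d) the map is continuous and its image is equicontinuous. The Schauder--Tychonoff theorem gives a fixed point, so \eqref{target} holds.

\textbf{Step 3. The feedback vanishes.} The function $\mathbf e=(\mathcal E-E_0,\mathcal I)$ is bounded. By \eqref{target} and Proposition \ref{pp-red}(b), $|\mathbf e'|\le C\sup|\mathbf e|$. Hence $|\ff'|\le C\sup|\mathbf e|$, and $\Theta_\delta\ff=\ff+O(\delta)\sup|\mathbf e|$. Inserting this in Proposition \ref{pp-red}(b), we find
\[
\mathbf e'=-\begin{pmatrix}|A_1'|^2+|A_2'|^2&I_c\\ I_c&|A_1|^2+|A_2|^2\end{pmatrix}\mathbf e+o(1)\sup|\mathbf e| .
\]
By Lemma \ref{lm-shad}, $I_c=O(\mu)$, and the integrals of the diagonal entries over unit intervals are bounded below by a positive constant. Integrating from $s=-\infty$ gives
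\[
\sup|\mathbf e|\le(C\mu+o(1))\sup|\mathbf e| .
\]
So $\mathbf e=0$, and therefore $\ff=0$. By Lemma \ref{lm-phys}, $X$ defines a global solution $\bv$ of the unforced equations \eqref{euler}.

\textbf{Step 4. The observables.} Let $\sigma_0$ be the piecewise linear function with $\sigma_0(\hat s_i)=i/\sqrt R$, and put $\sigma_1(t)=\sigma_0(\hat s(Rt))$. Then $\sigma_1(0)=0$ and $\sigma_1'=1+O(R^{-1/2}+\mu)$.

Consider a time interval that $\sigma_1$ maps onto $[i/\sqrt R,(i+1)/\sqrt R]$. On it, the averages of $b_2(Rt)$ and $\Sigma(\sigma_1(t))$ differ by $O(R^{-1/2}+\mu)$. Also $\alpha_2'=O(\mu)$. Since $k_l$ and $k_l'$ decay exponentially,
\begin{equation}\label{out}
\sum_jq_{lj}\hat A_j(t)=(k_l*\hat A_0)(t)+O(\mu)=e^{i\alpha_2(Rt)}(k_l*\Sigma)(\sigma_1(t))+O(R^{-1/2}+R\mu).
\end{equation}

The component $\dot y$ in \eqref{vel} is $2\sqrt3\rho$ times the radial velocity. Define
\[
\tilde\ell_j(\bv)=\int_\R\Phi_j(a)\big\langle e^{-ix}\,\dot y|_{y=Y(a)}\big\rangle\,da .
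\]
With an additional average over $\theta$ at fixed $x$, this is a bounded linear functional on $L^2(\Omega)$. Near the wells, $\dot y|_{y=Y(a)}=F_{tx}+O(\delta^2)$. So Proposition \ref{pp-red}(a) gives
\[
\tilde\ell_j(\bv(t))=iM^{-1}c_*\delta\,e^{it}\big(A_j(\delta t)+o(1)\big).
\]
Put
\[
\ell_l=\frac{4nM}{(b^+-b^-)c_*\delta}\sum_{j=1}^{2n+1}q_{lj}\mu^{-j}\tilde\ell_{j+2},\qquad T=\frac{RT_1}\delta,\qquad \sigma(t)=\frac{\sigma_1(T_1t)}{T_1}.
\]
By \eqref{demod} and \eqref{out},
\[
\big|\ell_l(\bv(Tt))\big|=\Gamma_l(\sigma(t))+O\big(T_1^{-1}+R^{-1/2}+R\mu\big)+o(1),
\]
uniformly in $t$ and $\Gamma$. Choosing the constants in the stated order gives \eqref{track} and $|\sigma'-1|\le\ep$.

\textbf{Step 5. The invariant set.} Let $\mathcal K$ be the closure in $H^k$ of the set of all values of these solutions, as $\Gamma$ varies. It is compact by Lemma \ref{lm-phys}. Its elements are helical. Their swirl is positive, because the uniform bound \eqref{taylor} passes to the limit.

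By the Arzel\`a--Ascoli theorem, every point of $\mathcal K$ lies on a locally uniform limit of time translates of our solutions. Such a limit is a global solution with values in $\mathcal K$. Since $H^k$ solutions are unique, $\mathcal K$ is invariant, and the flow on it is continuous. This proves Theorem \ref{thm1}.\qed

\subsection{Proof of Corollary \ref{cor}}
For (1), take the orbit as the path $\Gamma$.

For (2), let $\mathsf a\in\{0,1\}^\Z$. Let $\Gamma_1$ be the piecewise linear function with $\Gamma_1(2i)=\frac12$ and $\Gamma_1(2i+1)=\mathsf a_i$, and let the other components vanish. Then $|\Gamma_1-\frac12|=\frac12\operatorname{dist}(\cdot,2\Z)$.

Take two such sequences $\mathsf a$ and $\tilde{\mathsf a}$, and a positive integer $q$. Suppose that the functions $|\ell_1(\bv(Tt))|$ of the two solutions differ by at most $\ep$ on $[0,3q+3]$. Then $|\Gamma_1\circ\sigma-\tilde\Gamma_1\circ\tilde\sigma|\le3\ep$ on this interval.

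Suppose that $|\sigma-\tilde\sigma|=\frac12$ at some time in $[0,3q]$. Within three more units of time $\sigma$ reaches $2\Z$. At that moment $|\sigma-\tilde\sigma|\in[0.44,0.56]$, so the two paths differ by at least $0.22$. This is a contradiction. Hence $|\sigma-\tilde\sigma|<\frac12$ on $[0,3q]$. Evaluating at the times where $\sigma=2i+1$ shows that $\mathsf a_i=\tilde{\mathsf a}_i$ for $0\le i<q$.

So $\mathcal K$ contains $2^q$ orbits that are pairwise separated, by a distance independent of $q$, during a time $(3q+3)T$. The entropy bound follows.\qed

\end{document}
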